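\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\p{\partial}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cK{{\mathcal K}}
\def\cM{{\mathcal M}}
\def\cH{{\mathcal H}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{defn}[prop]{Definition}
\newtheorem{conj}[prop]{Conjecture}
\numberwithin{equation}{section}

\begin{document}
\title{Singularities of energy-minimizing polyharmonic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study maps from a domain in $\R^n$ to an arbitrary closed manifold which minimize $\int|\nabla^ku|^2$, where $n>2k$. We determine the dimensions in which these maps satisfy a monotonicity formula and have homogeneous tangent maps. This happens exactly when $n\le n_k$, for an explicit number $n_k\ge 2k+4$; for example $n_3=30$. In this range we prove the optimal partial regularity theorem: the singular set has dimension at most $n-2k-1$, and it is discrete when $n=2k+1$. When $n>n_k$, a spiral $|x|^{i\tau}$ is an energy-minimizing map into the circle with no homogeneous tangent map. The main technical tool is an extension lemma for $W^{k,2}$ maps. It shows, in all dimensions, that bounded sequences of energy-minimizers have no defect measure.
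\end{abstract}

\maketitle

\section{Introduction}

We study maps from an open set $\Omega\subset\R^n$ to a smooth closed submanifold $N\subset\R^L$ which minimize the energy functional
\[
E(u;\Omega)=\int_\Omega|\nabla^ku|^2dx,\qquad u\in W^{k,2}(\Omega,N).
\]
Its critical points are the \emph{(extrinsic) polyharmonic maps}. Replacing $\nabla^ku$ by $\Delta^{k/2}u$, or by $\nabla\Delta^{(k-1)/2}u$, does not change the minimizers. We are interested in the singular set $\Sing(u)$, the complement of the largest open set on which $u$ is smooth.

When $k=1$, Schoen and Uhlenbeck \cite{SU} proved that the singular set of a minimizer has dimension at most $n-3$. When $k=2$, a monotonicity formula and partial regularity are due to Chang--Wang--Yang \cite{CWY}, Wang \cite{Wang} and Angelsberg \cite{An}, and Scheven \cite{Sch} proved the bound $n-5$ for minimizers. Much less is known for $k\ge3$. Gastel and Scheven \cite{GS} proved smoothness in the critical dimension $n=2k$. For $n>2k$, Angelsberg and Pumberger \cite{AP} obtained a regularity result assuming higher integrability. Gastel \cite{Ga} proved that $\cH^{n-2k}(\Sing(u))=0$ for minimizers into targets of sufficiently simple topology. Blatt \cite{Bl} found a monotonicity formula for $k=3$ in dimensions up to $20$.

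The expected bound is $n-2k-1$. Its proof for $k\le2$ rests on a monotonicity formula and on the strong compactness of minimizers, and both have been missing for general $k$. We prove compactness in all dimensions, and we find exactly when there is a monotonicity formula. Throughout the paper $k\ge2$ and $d=n-2k>0$. For $z\neq0$ in the closed first quadrant of $\mathbb C$, put
\begin{equation}\label{angle}
\vartheta(z)=\sum_{j=0}^{k-1}\big(\arg(z+2j)-\arg(z+2j+d)\big),\qquad \arg\in[0,\pi/2].
\end{equation}
For $\tau>0$ the number $\vartheta(i\tau)$ increases with $n$. We define
\[
n_k=\sup\{n>2k:\ \vartheta(i\tau)<\pi\text{ for all }\tau>0\}.
\]
We shall see that $n_2=\infty$, that $n_3=30$, that $2k+4\le n_k<\infty$ for all $k\ge3$, and that $n_k=2k+4$ for $k\geq33$. Our first result is the optimal partial regularity theorem in this range, with no assumption on $N$.

\begin{thm}\label{main1}
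Let $2k<n\le n_k$ and let $u:\Omega\to N$ be energy-minimizing. Then
\[
\dim_{\cH}\Sing(u)\le n-2k-1,
\]
and $\Sing(u)$ is discrete if $n=2k+1$. Moreover $|\nabla^ju|^{1/j}\in L^q_{loc}(\Omega)$ for all $j\ge1$ and $q<2k+1$, the derivatives being taken on the regular set. These bounds are sharp: there is an energy-minimizing map into $S^{2k}$ whose singular set has dimension $n-2k-1$ and whose gradient is not in $L^{2k+1}_{loc}$.
\end{thm}

Our second result explains the number $n_k$. A \emph{tangent map} of $u$ at $x_0$ is a weak $W^{k,2}_{loc}(\R^n)$ limit of maps $u(x_0+r_i\,\cdot)$ with $r_i\to0$. We call a map $v$ \emph{homogeneous} if $x\cdot\nabla v=0$.

\begin{thm}\label{main2}
\emph{(a)} If $2k<n\le n_k$, then energy-minimizing maps satisfy the monotonicity formula of Proposition \ref{mono}. Tangent maps exist at every point, and they are all homogeneous and energy-minimizing.

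\emph{(b)} If $n>n_k$, there is $\tau>0$ such that
\[
u(x)=\big(\cos(\tau\log|x|),\ \sin(\tau\log|x|),\ 0,\dots,0\big)
\]
is an energy-minimizing map from $\R^n$ to $S^m$, for every $m\ge1$. It has a circle of tangent maps at the origin, and none of them is homogeneous.
\end{thm}

The map in (b) is invariant under a nontrivial dilation. Any scale-invariant quantity which is monotone in the radius is therefore constant on it, although the map is not homogeneous. In this sense there is no monotonicity formula when $n>n_k$. The example also contrasts with Simon's theorem \cite{Si} for $k=1$, by which a tangent map with an isolated singularity is unique when the target is real analytic.

Compactness, on the other hand, does not depend on monotonicity.

\begin{thm}\label{main3}
Let $n>2k$ be arbitrary. If energy-minimizing maps $u_i:\Omega\to N$ converge weakly in $W^{k,2}_{loc}$ to $u$, then they converge strongly in $W^{k,2}_{loc}$, and $u$ is energy-minimizing.
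\end{thm}

Let us describe the proofs. For Theorem \ref{main3} we follow the strategy of W.~He \cite{He}, who treated minimizing sequences of almost complex structures in $W^{2,2}$ in dimension four; see \cite{GN,HJL} for maps in the critical dimension. One joins $u_i$ to its weak limit across a thin annulus, using a cutoff function, a local average and a projection. The defect measure of a ball, in the sense of Lin \cite{Lin}, is then bounded by the mass which a Radon measure gives to its boundary. Hence it vanishes.

In the critical dimension, local averages of a map of small energy stay close to $N$ at all scales. This fails when $n>2k$. For $k=1$ one uses instead the lemma of Luckhaus \cite{Lu}, which pushes both maps to a skeleton of a fine grid. For $k\ge2$ this creates large higher derivatives, even if the maps are smooth. Our remedy is to push only the difference between a map and a local average, except where the average oscillates; there the energy is large enough to pay for the deformation. The deformation itself is a variant of the opening and thickening constructions of Bousquet--Ponce--Van Schaftingen \cite{BPV}.

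For Theorem \ref{main2} we expand in spherical harmonics and use the variable $\log|x|$, as in Maz'ya's work on weighted positivity of $(-\Delta)^k$ \cite{Ma}. The terms of the resulting Pohozaev identity need not have a sign one by one. Instead we factor its symbol, which is nonnegative as long as $\vartheta\le\pi$. A frequency $\tau$ with $\vartheta(i\tau)=\pi$ produces the spiral. Theorem \ref{main1} then follows from an $\epsilon$-regularity lemma and Federer's dimension reduction \cite{Fe}. For $k=1,2$, its integrability statement goes back to Cheeger--Naber \cite{CN} and Breiner--Lamm \cite{BL}.

We do not decide whether the bound $n-2k-1$ persists when $n>n_k$. In the Appendix we compute the numbers $n_k$, record what our method gives in high dimensions, and state a conjecture.

\section{The monotonicity formula and its failure}

In this section we derive the monotonicity formula and prove Theorem \ref{main2}. Constants $c,C>0$ depend only on $n,k,N$ unless we indicate otherwise.

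\begin{defn}
A map $u\in W^{k,2}_{loc}(\Omega,N)$ is energy-minimizing if $E(u;B)\le E(v;B)$ for every ball $B\Subset\Omega$ and every $v\in W^{k,2}(B,N)$ which agrees with $u$ near $\p B$.
\end{defn}

Fix $\eta>0$ and a smooth compactly supported map $\Pi:\R^L\to\R^L$ which is the nearest point projection on $\{\dist(\cdot,N)\le4\eta\}$. We write
\[
e(u)=\sum_{j=1}^k|\nabla^ju|^{2k/j},\qquad H_u(x,r)=\sum_{j=1}^kr^{2j-n}\int_{B_r(x)}|\nabla^ju|^2 .
\]
The chain rule gives $e(S\circ f)\le C_S\,e(f)$ when $S$ is smooth with bounded derivatives. Let $u$ take values in $N$, and let $\bar u$ be its mean on $B_r(x)$. The Gagliardo--Nirenberg inequality
$\|\nabla^jf\|_{L^{2k/j}}\le C\|f\|_{L^\infty}^{1-j/k}\|f\|_{W^{k,2}}^{j/k}$ on the unit ball and the usual interpolation inequality, applied to $u-\bar u$, give
\begin{equation}\label{gn}
c\,r^{-d}\int_{B_r(x)}e(u)\le H_u(x,r)\le Cr^{-d}E(u;B_r(x))+Cr^{-n}\int_{B_r(x)}|u-\bar u|^2 .
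\end{equation}

Let $u$ be energy-minimizing. The variations $\Pi(u+s\phi)$ give the Euler--Lagrange equation
\begin{equation}\label{el}
\int\big\langle\nabla^ku,\nabla^k(d\Pi(u)\phi)\big\rangle=0,\qquad\phi\in C_c^\infty(\Omega,\R^L).
\end{equation}
For a smooth vector field $X$ with compact support in a ball $B\Subset\Omega$, put
\[
Q_X(f)=\frac{d}{ds}\Big|_{s=0}E\big(f\circ(\mathrm{id}+sX);B\big).
\]
A change of variables shows that $Q_X$ is a bounded quadratic form on $W^{k,2}(B,\R^L)$. For smooth $f$ it equals $2\int\langle(-\Delta)^kf,X\cdot\nabla f\rangle$. A minimizer is \emph{stationary}, that is, $Q_X(u)=0$ for all such $X$. Only this property is needed for monotonicity.

\begin{prop}\label{mono}
Let $2k<n\le n_k$. There is a bounded quadratic form $\Theta$ on $W^{k,2}(B_1,\R^L)$ with the following property. If $u\in W^{k,2}(B_1,N)$ is stationary, then $\Theta_u(r)=\Theta(u(r\,\cdot))$ is nondecreasing in $r\in(0,1]$, and
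\begin{equation}\label{density}
c\,r^{-d}E(u;B_{r/8})-C\le\Theta_u(r)\le Cr^{-d}E(u;B_r)+C.
\end{equation}
Every tangent map of $u$ at the origin is homogeneous.
\end{prop}

First we compute the symbol of $(-\Delta)^k$. If $Y$ is a spherical harmonic of degree $\ell$, then $-\Delta(r^zY)=(\ell-z)(\ell+n-2+z)r^{z-2}Y$. Iterating, we get
\begin{equation}\label{symbol}
(-\Delta)^k(r^zY)=P_\ell(z)r^{z-2k}Y,\qquad P_\ell(z)=\prod_{j=0}^{k-1}(\ell+2j-z)(\ell+2j+d+z).
\end{equation}
In particular, for $\tau>0$,
\begin{equation}\label{phase}
P_\ell(i\tau)=|P_\ell(i\tau)|\,e^{-i\vartheta(\ell+i\tau)}\neq0 .
\end{equation}
We say that a family of real polynomials $G_\ell(z,w)=\sum_{a+b\le2k}g^\ell_{ab}z^aw^b$, $\ell\ge0$, is \emph{admissible} if $|g^\ell_{ab}|\le C(\ell+1)^{2k-a-b}$.

\begin{lemma}\label{factor}
Let $2k<n\le n_k$. There are real polynomials $D_\ell(z)$ of degree at most $k$ and $M_\ell(z,w)$ such that
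\begin{equation}\label{algebra}
wP_\ell(z)+zP_\ell(w)=(z+w)M_\ell(z,w)-2D_\ell(z)D_\ell(w).
\end{equation}
The families $M_\ell(z,w)$ and $D_\ell(z)D_\ell(w)$ are admissible, and $D_\ell(i\tau)\ne0$ for real $\tau\ne0$.
\end{lemma}

\begin{proof}
The function $\vartheta$ is bounded and harmonic in the open quadrant. It is continuous up to the boundary except at $0$, and it tends to zero at infinity. It vanishes on the real axis and is less than $\pi$ on the imaginary axis. By the maximum principle $\vartheta<\pi$ everywhere. Each term of \eqref{angle} is positive when $\im z>0$, so $0<\vartheta(\ell+i\tau)<\pi$ for $\ell\ge0$ and $\tau>0$.

Consider the even real polynomial $q_\ell(z)=\frac12z(P_\ell(z)-P_\ell(-z))$. By \eqref{phase},
\[
q_\ell(i\tau)=-\tau\im P_\ell(i\tau)>0\qquad(\tau\ne0).
\]
The roots of $q_\ell$ are symmetric about both axes. The only root on the imaginary axis is $0$, which has even multiplicity. Taking the roots in the right half plane and half of those at $0$, we obtain a real polynomial $D_\ell$ with $q_\ell(z)=D_\ell(z)D_\ell(-z)$.

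As a polynomial in $(\ell,z)$, $P_\ell(z)$ has leading part $(\ell^2-z^2)^k$, which is even in $z$. Hence $q_\ell(z)$ has total degree at most $2k$ in $(\ell,z)$. It follows that $(\ell+1)^{-k}D_\ell(i(\ell+1)\tau)$ has degree at most $k$ and is bounded on $[-1,1]$, uniformly in $\ell$. So the coefficient of $z^a$ in $D_\ell$ is $O((\ell+1)^{k-a})$.

Finally, $wP_\ell(z)+zP_\ell(w)+2D_\ell(z)D_\ell(w)$ vanishes for $w=-z$. Its homogeneous part of degree $m$ in $(z,w)$ is therefore divisible by $z+w$, and has coefficients $O((\ell+1)^{2k+1-m})$. The quotient $M_\ell$ is thus admissible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mono}]
Write $U(t,y)=u(e^ty)$ for $t<0$ and $y\in S^{n-1}$. Let $U_\ell(t)$ be the component of $U(t,\cdot)$ in the spherical harmonics of degree $\ell$. With norms and inner products taken in $L^2(S^{n-1})$, put
\[
[U]_j^2(t)=\sum_\ell\sum_{a\le j}(\ell+1)^{2(j-a)}\|\p_t^aU_\ell(t)\|^2 .
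\]
Then $\int_I[U]_j^2dt$ is equivalent to the squared $W^{j,2}$ norm on $I\times S^{n-1}$. For an admissible family $G$, a test function $\xi(t)$ and smooth $U$, we define
\[
G(\xi,U)=\sum_{\ell,a,b}g^\ell_{ab}\int\xi\,\langle\p_t^aU_\ell,\p_t^bU_\ell\rangle\,dt .
\]
Since $a+b\le2k$, we can integrate by parts until at most $k$ derivatives fall on each factor $U_\ell$. This gives
\begin{equation}\label{bounded}
|G(\xi,U)|\le C\|\xi\|_{C^k}\int_{\operatorname{supp}\xi}[U]_k^2\,dt,
\end{equation}
so $G(\xi,\cdot)$ extends continuously to $W^{k,2}_{loc}$.

Take $X=\xi(\log|x|)\,|x|^{-d}x$. For smooth $\R^L$-valued $u$, \eqref{symbol} gives
\[
Q_X(u)=2\sum_\ell\int\xi\,\langle P_\ell(\p_t)U_\ell,\p_tU_\ell\rangle\,dt .
\]
Multiplying a polynomial by $z+w$ corresponds to differentiating the associated quadratic expression in $t$. Hence \eqref{algebra} yields
\begin{equation}\label{pohozaev}
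Q_X(u)=-M(\xi',U)-2\int\xi\sum_\ell\|D_\ell(\p_t)U_\ell\|^2dt .
\end{equation}
By density this holds for all $u\in W^{k,2}$. If $u$ is stationary, the distribution $\cM:\xi\mapsto M(\xi,U)$ therefore satisfies
\begin{equation}\label{formula}
\cM'=2\sum_\ell\|D_\ell(\p_t)U_\ell\|^2 .
\end{equation}
So $\cM$ is a nondecreasing, locally absolutely continuous function on $(-\infty,0)$.

Fix $\varphi\in C_c^\infty((-3,0))$ with $0\le\varphi\le1$ and $\varphi=1$ on $[-2,-1]$. Put $\rho=\varphi^{2k}e^{dt}$ and $\Theta(u)=M(\rho,U)$. Then
\[
\theta(s):=\Theta_u(e^s)=\int\rho(t)\cM(t+s)\,dt
\]
is nondecreasing. By \eqref{bounded} and \eqref{gn}, $|\Theta_u(r)|\le Cr^{-d}E(u;B_r)+C$. This is the upper bound in \eqref{density}. It also shows that $e^{ds}\theta(s)\to0$ as $s\to-\infty$.

Next we prove the lower bound. Let $G_\ell=d\cdot M_\ell+2D_\ell(z)D_\ell(w)$. We claim that for every $u\in W^{k,2}(B_1,N)$,
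\begin{equation}\label{garding}
G(\rho,U)\ge c\int_{-2}^{-1}[U]_k^2\,dt-C .
\end{equation}
Let $f=\varphi^k(\log|x|)u$. If $X=x$ near the support of $f$, then $Q_X(f)=-d\cdot E(f;B_1)$ by scaling. Thus \eqref{pohozaev} gives $G(e^{dt},\varphi^kU)=d\cdot E(f;B_1)$. Denote $m_j^2=\int_{-3}^0\varphi^{2j}[U]_j^2\,dt$. By the Poincar\'e inequality and the Leibniz rule,
\[
G(e^{dt},\varphi^kU)\ge c\,m_k^2-C\sum_{j<k}m_j^2 .
\]
Expand $G(e^{dt},\varphi^kU)-G(\rho,U)$ by the Leibniz rule and integrate by parts as before. We obtain finitely many terms
\[
\sum_\ell c_\ell\int\gamma\,\langle\p_t^aU_\ell,\p_t^bU_\ell\rangle\,dt,\qquad a,b\le k,
\]
in each of which some number $i\ge1$ of derivatives has fallen on the weights. Here $a+b\le2k-i$, $|\gamma|\le C\varphi^{2k-i}$ and $|c_\ell|\le C(\ell+1)^{2k-i-a-b}$. Choose $j\in[a,k]$ and $j'\in[b,k]$ with $j+j'=2k-i$. The term is then at most $Cm_jm_{j'}$, and one of $j,j'$ is less than $k$.

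The Cauchy--Schwarz inequality and one integration by parts give $m_j^2\le Cm_{j-1}(m_j+m_{j+1})$ for $1\le j<k$. By induction, $m_j\le\epsilon m_k+C_\epsilon m_0$ for $j<k$ and any $\epsilon>0$. Since $N$ is compact, $m_0\le C$. This proves \eqref{garding}.

We apply \eqref{garding} to $u(e^s\,\cdot)$. By \eqref{formula} it reads
\[
\theta'(s)+d\cdot\theta(s)\ge c\int_{s-2}^{s-1}[U]_k^2\,dt-C .
\]
Multiplying by $e^{ds}$ and integrating from $-\infty$, we get
\[
e^{ds}(\theta(s)+C)\ge c\int_{-\infty}^{s-2}e^{dt}[U]_k^2\,dt\ge c\,E(u;B_{e^{s-2}}).
\]
Since $e^2<8$, this completes the proof of \eqref{density}.

In particular $\cM$ is bounded below, so the right side of \eqref{formula} is integrable near $-\infty$. A tangent map $V(t,y)$ is a weak limit of translates $U(t+s_i,y)$ with $s_i\to-\infty$. Hence $D_\ell(\p_t)V_\ell=0$ on $\R$ for every $\ell$. Since $V_\ell$ is bounded and $D_\ell$ has no nonzero imaginary root, $V_\ell$ is constant. So the tangent map is homogeneous.
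\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $n\le n_k$ and $B_R(x)\Subset\Omega$. Proposition \ref{mono} gives
\begin{equation}\label{morrey}
r^{-d}E(u;B_r(x))\le CR^{-d}E(u;B_R(x))+C\qquad(0<r\le R).
\end{equation}
So the rescalings of $u$ at a point are bounded in $W^{k,2}_{loc}(\R^n)$, and tangent maps exist. They are homogeneous by Proposition \ref{mono}. They are energy-minimizing by Theorem \ref{main3}, which we prove independently in the next section. This is (a).

Now let $n>n_k$. Since $\vartheta(i\tau)\to0$ as $\tau\to\infty$, there is $\tau>0$ with $\vartheta(i\tau)=\pi$. By \eqref{phase}, $P_0(i\tau)=-\kappa$ with $\kappa>0$. The map $u=|x|^{i\tau}\in S^1\subset S^m$ belongs to $W^{k,2}_{loc}\cap W^{2k,1}_{loc}$ because $n>2k$, and
\[
(-\Delta)^ku=-\kappa|x|^{-2k}u .
\]
Let $v=u+\phi$ be a competitor in a ball $B$. By mollification, we may test the equation with the bounded function $\phi$. Since $|u|=|v|=1$, we have $2\langle u,\phi\rangle=-|\phi|^2$. Hence
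\[
E(v;B)-E(u;B)=\int|\nabla^k\phi|^2+\kappa\int|x|^{-2k}|\phi|^2\ge0 .
\]
Finally $u(rx)=r^{i\tau}u(x)$, so the tangent maps at $0$ are the maps $e^{i\alpha}u$, $\alpha\in\R$. This is (b).
\end{proof}

\section{Compactness of energy-minimizers}

In this section $n>2k$ is arbitrary. Given $R>0$, we write $A_h=\{x:\ ||x|-R|<h\}$. Theorem \ref{main3} is a consequence of the following extension lemma.

\begin{lemma}\label{glue}
For every $\Lambda>0$ there is $\delta>0$ with the following property. Let $0<h\le R/4$ and let $u,v\in W^{k,2}(A_{2h},N)$ satisfy
\[
h^{-d}\int_{A_{2h}}\big(e(u)+e(v)\big)\le\Lambda,\qquad h^{-n}\int_{A_{2h}}|u-v|^2\le\delta .
\]
Then there is $w\in W^{k,2}(A_{2h},N)$, with $w=v$ for $|x|\le R-h$ and $w=u$ for $|x|\ge R+h$, such that
\begin{equation}\label{glueest}
\int_{A_h}e(w)\le C\int_{A_{2h}}\big(e(u)+e(v)+h^{-2k}|u-v|^2\big).
\end{equation}
The constant $C$ does not depend on $\Lambda$, $R$ or $h$.
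\end{lemma}

We first prove the theorem, assuming the lemma.

\begin{proof}[Proof of Theorem \ref{main3}]
We have $u_i\to u$ strongly in $W^{k-1,2}_{loc}$, so $u$ takes values in $N$. By \eqref{gn} we may pass to a subsequence such that
\[
e(u_i)\,dx\rightharpoonup\mu,\qquad|\nabla^k(u_i-u)|^2dx\rightharpoonup\lambda
\]
as Radon measures. Then $|\nabla^ku_i|^2dx\rightharpoonup|\nabla^ku|^2dx+\lambda$, and $\lambda$ is the defect measure.

Let $B\Subset\Omega$ be a ball, which we may assume is centered at $0$. Let $v$ be a competitor for $u$ in $B$, extended by $u$. Choose $R$ with $B\Subset B_R\Subset\Omega$, and $h\le R/4$ so small that $A_{2h}\Subset\Omega\setminus\overline B$. For large $i$, Lemma \ref{glue} gives a map $w_i$ on $A_{2h}$ which equals $u$ on the inner side and $u_i$ on the outer side. Extended by $v$ inside, it is a competitor for $u_i$. Hence
\[
E(u_i;B_R)\le E(v;B_R)+C\int_{A_{2h}}\big(e(u_i)+e(u)+h^{-2k}|u_i-u|^2\big).
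\]
Letting $i\to\infty$ and then $h\to0$, we obtain
\[
E(u;B_R)+\lambda(B_R)\le E(v;B_R)+C\mu(\p B_R).
\]
The last term vanishes for all but countably many $R$. So $u$ is energy-minimizing. The choice $v=u$ shows that $\lambda=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{glue}]
By scaling we may assume $h=5n$. Let $I$ denote the integral on the right side of \eqref{glueest}. We shall take $w=\Pi\circ g$, where
\begin{equation}\label{defg}
g=(1-\psi)\,v\circ F+\psi\,u\circ F+T(\bar v-\bar v\circ F).
\end{equation}
Here $\psi$ is a cutoff function and $F$ is a deformation of the annulus; both are singular in codimension $2k+1$. Where $0<\psi<1$, the map $F$ takes values in a $(2k-1)$-dimensional complex, on which $u$ and $v$ are uniformly close. The last term involves a local average $\bar v$ and a truncation $T$. It is uniformly small, and it cancels the large derivatives which $F$ would create from the slowly varying part of $v$.

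\medskip
\emph{Step 1. The deformation and the cutoff function.}
Let $t_i(x)=\dist(x_i,\Z+\frac12)$, and let $t_*(x)$ be the $(2k+1)$-th smallest of $t_1(x),\dots,t_n(x)$. The set $Y=\{t_*=0\}$ is a periodic union of planes of codimension $2k+1$, and $t_*\le\dist(\cdot,Y)\le\sqrt n\,t_*$. A multiple of the regularized distance to $Y$ \cite[Chapter VI]{St} gives $\varrho\in C^\infty(\R^n\setminus Y)$ with
\[
c\,t_*\le\varrho\le t_*/4,\qquad|\nabla^j\varrho|\le C_j\varrho^{1-j}.
\]
Note that $\varrho\le1/8$, and that $\int_{B_{2n}(y)}\varrho^{-2k}\le C$ for all $y$.

Choose smooth odd functions $S_1,S_2:\R\to[-\frac12,\frac12]$ with $S_1=\frac12$ on $[1,\infty)$, $S_2=0$ on $[0,1]$ and $S_2=\frac12$ on $[2,\infty)$. For $x\notin Y$ and $m\in\Z+\frac12$ with $|x_i-m|\le\frac12$, put
\[
\Phi_i(x)=m+S_1\Big(\frac{x_i-m}{\varrho(x)}\Big),\qquad\Psi_i(x)=m+S_2\Big(\frac{x_i-m}{\varrho(x)}\Big).
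\]
Both equal the integer nearest to $x_i$ when $t_i\ge2\varrho$. So $\Phi$ and $\Psi$ are well defined and smooth off $Y$. They move points by at most $\sqrt n$, and $|\nabla^j\Phi|+|\nabla^j\Psi|\le C\varrho^{-j}$ for $1\le j\le k$.

Let $K$ be the $(2k-1)$-skeleton of the unit grid, that is, the set of points with at most $2k-1$ non-integer coordinates. For every $x\notin Y$,
\begin{equation}\label{alt}
\Phi(x)\in K\qquad\text{or}\qquad\Psi(x)\in\tfrac12\Z^n .
\end{equation}
Indeed, at most $2k$ indices satisfy $t_i<\varrho$, and $\Phi_i$ is an integer for all other indices. If there are fewer than $2k$ such indices, then $\Phi(x)\in K$. If there are exactly $2k$, then $\Psi_i\in\Z+\frac12$ for these indices. The remaining ones satisfy $t_i\ge t_*\ge4\varrho$, so for them $\Psi_i\in\Z$.

Take a smooth partition of unity $\{\beta(\cdot-p)\}_{p\in\frac12\Z^n}$ with $\beta$ supported in $(-\frac12,\frac12)^n$. The function $\psi_0=\sum_{|p|>R}\beta(\cdot-p)$ takes only the values $0$ and $1$ on $\frac12\Z^n$. Put $\psi=\psi_0\circ\Psi$ and $Z=\{0<\psi<1\}$. Then $\psi=0$ for $|x|\le R-2n$ and $\psi=1$ for $|x|\ge R+2n$. By \eqref{alt},
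\begin{equation}\label{skeleton}
\Phi(Z)\subset K\cap A_{3n}.
\end{equation}

Choose radial cutoff functions $\chi\in C_c^\infty(A_{3n})$ and $\zeta\in C_c^\infty(A_{5n})$, with derivatives bounded independently of $R$, such that $\chi=1$ on $A_{2n}$, $\zeta=1$ on $A_{3n}$ and $|\nabla\zeta|\le\frac12$. For $a\in B_1$ we define
\[
F_a(x)=x+\chi(x)(\Phi(x)-x)+\zeta(x)a .
\]
This map moves points by less than $2n$, and it is the identity outside a compact subset of $A_{5n}$. Let $\omega=1/\varrho$ on $A_{3n}$ and $\omega=1$ elsewhere. Then $|\nabla^jF_a|+|\nabla^j\psi|\le C\omega^j$ for $1\le j\le k$. Moreover, for every Borel function $\phi\ge0$,
\begin{equation}\label{average}
\int_{B_1}\int_{A_{5n}}\phi(F_a(x))\,\omega(x)^{2k}\,dx\,da\le C\int_{A_{7n}}\phi .
\end{equation}
To see this, note that for $x\in A_{3n}$ we have $F_a(x)=F_0(x)+a$. The integral in $a$ is then at most $\int_{B_{2n}(x)}\phi$, and we use Fubini's theorem and the local integrability of $\varrho^{-2k}$. Outside $A_{3n}$, $F_a$ agrees with the diffeomorphism $x+\zeta(x)a$, whose Jacobian is at least $\frac12$.

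\medskip
\emph{Step 2. Composition with $F_a$.}
Let $f\in W^{k,2}\cap L^\infty(A_{8n})$ be a Borel function. We claim that $f\circ F_a$ and $\psi\,f\circ F_a$ belong to $W^{k,2}$ for almost every $a$, and that
\begin{equation}\label{compose}
\int_{B_1}\int_{A_{5n}}\big(e(f\circ F_a)+e(\psi\,f\circ F_a)\big)\,dx\,da\le C\sum_{j=1}^k\|f\|_{W^{j,2k/j}(A_{7n})}^{2k/j}.
\end{equation}
If $f$ is smooth, both functions are smooth off $Y$, and their derivatives of order $j$ are bounded by $C\omega^j\sum_{i\le j}|\nabla^if|\circ F_a$. These bounds are square integrable, and almost every line parallel to a coordinate axis misses $Y$. So the functions are in $W^{k,2}$, and \eqref{compose} follows from \eqref{average}.

In general we mollify $f$. The mollifications converge almost everywhere, and locally in each $W^{j,2k/j}$. By \eqref{average} the compositions converge for almost every $(x,a)$. The claim follows by applying \eqref{compose} to differences.

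\medskip
\emph{Step 3. The energy estimate.}
Let $\bar v$ be the convolution of $v$ with a fixed kernel in $C_c^\infty(B_1)$ which reproduces polynomials of degree less than $k$. The derivatives of $\bar v$ up to order $k$ are bounded by $C$. Let $T:\R^L\to\R^L$ be smooth and compactly supported, with $T(y)=y$ for $|y|\le\eta$ and $|T|\le2\eta$. Define $g=g_a$ by \eqref{defg} with $F=F_a$. Then $g_a=v$ for $|x|\le R-h$ and $g_a=u$ for $|x|\ge R+h$. We rewrite it as
\[
g_a=\bar v+(v-\bar v)\circ F_a+\psi\,(u-v)\circ F_a+b_a,\qquad b_a=(T-\mathrm{id})(\bar v-\bar v\circ F_a),
\]
and we estimate the four terms.

Clearly $\int_{A_{5n}}e(\bar v)\le CI$. For the next two terms, let $y\in A_{7n}$, $1\le j\le k$ and $q=2k/j\ge2$. Subtracting a polynomial of degree less than $j$ from $v$ does not change $v-\bar v$. So the Poincar\'e inequality gives
\[
\|v-\bar v\|_{W^{j,q}(B_1(y))}^q\le C\int_{B_2(y)}|\nabla^jv|^q .
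\]
By interpolation, and since $u-v$ is bounded,
\[
\|u-v\|^q_{W^{j,q}(B_1(y))}\le C\int_{B_1(y)}\big(|\nabla^j(u-v)|^q+|u-v|^2\big).
\]
We sum over a covering with bounded overlap. It follows that the right side of \eqref{compose} is at most $CI$, both for $f=v-\bar v$ and for $f=u-v$.

The last term is smooth off $Y$ and satisfies $e(b_a)\le C\omega^{2k}$. It vanishes outside
\[
W=\Big\{x\in A_{5n}:\ \sup_{B_{2n}(x)}|\nabla\bar v|\ge\frac{\eta}{2n}\Big\}.
\]
If $x\in W$, then $\int_{B_{2n+1}(x)}|\nabla v|^{2k}\ge c$. A maximal $1$-separated subset of $W$ therefore has at most $CI$ points. Hence $\int e(b_a)\le C\int_W\omega^{2k}\le CI$. Altogether $g_a\in W^{k,2}$ for almost every $a$, and
\begin{equation}\label{energy}
\int_{B_1}\int_{A_h}e(g_a)\,dx\,da\le CI .
\end{equation}

\medskip
\emph{Step 4. The distance to $N$.}
For a function $f$, let $s_f(a)$ be the essential supremum of $|f\circ F_a|$ on $Z$. On $Z$ we have $F_a=\Phi+a$. If $\sigma$ is a $(2k-1)$-dimensional cell of $K$, the embedding $W^{1,2k}(\sigma)\subset C^0(\sigma)$ is compact. So for smooth $f$ and any $\epsilon>0$,
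\[
\sup_{\sigma+a}|f|^{2k}\le\int_{\sigma+a}\big(\epsilon|\nabla f|^{2k}+C_\epsilon|f|^{2k}\big)\,d\cH^{2k-1}.
\]
We sum over the cells which meet $A_{3n}$ and integrate in $a$. By \eqref{skeleton},
\[
\int_{B_1}s_f(a)^{2k}da\le C\int_{A_{7n}}\big(\epsilon|\nabla f|^{2k}+C_\epsilon|f|^{2k}\big).
\]
By mollification and Fatou's lemma this holds also for $f=u-v$. The right side is then at most $C(\epsilon\Lambda+C_\epsilon\delta)$.

We choose $\epsilon$ and then $\delta$ so small that $s_{u-v}\le\eta$ on at least half of $B_1$. By \eqref{energy}, there is such a point $a$ with $g_a\in W^{k,2}$ and $\int_{A_h}e(g_a)\le CI$. The sum of the first two terms of \eqref{defg} lies in $N$ off $Z$, and within $\eta$ of $N$ on $Z$. Hence $\dist(g_a,N)\le3\eta$ almost everywhere, and $w=\Pi\circ g_a$ has the required properties.
\end{proof}

\section{The singular set of an energy-minimizer}

In this section we prove Theorem \ref{main1}. We use the following theorem of Gastel and Scheven \cite{GS}: in any dimension $n\ge2k$, a H\"older continuous solution $u\in W^{k,2}(\Omega,N)$ of \eqref{el} is smooth. The next two lemmas hold for all $n>2k$.

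\begin{lemma}\label{epsreg}
There is $\epsilon_0>0$ with the following property. If $u$ is energy-minimizing, $B_r(x)\Subset\Omega$ and $H_u(x,r)\le\epsilon_0$, then $u$ is smooth in $B_{r/2}(x)$, and $|\nabla^ju|\le C_jr^{-j}$ on $B_{r/8}(x)$ for all $j$.
\end{lemma}

\begin{proof}
We may assume $B_r(x)=B_1$, and we write $H(r)=H_u(0,r)$. Let $\bar u$ be the mean of $u$ on $B_1$, and let $p\in N$ be a point nearest to $\bar u$. Then $|u-p|\le2|u-\bar u|$.

Given $h\le1/16$, by \eqref{gn} there is $R\in[\frac12,\frac34]$ with $\int_{A_{2h}}e(u)\le ChH(1)$. If $H(1)$ is small, depending on $h$, then Lemma \ref{glue} applies with $v\equiv p$. Minimality gives
\[
E(u;B_{1/2})\le ChH(1)+Ch^{-2k}\int_{B_1}|u-\bar u|^2 .
\]
We use \eqref{gn} again and fix $h$ small. Whenever $H(1)$ is sufficiently small, we get
\begin{equation}\label{cacc}
H(1/2)\le\frac18H(1)+C\int_{B_1}|u-\bar u|^2 .
\end{equation}

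We claim that there are $\sigma\in(0,1)$ and $\epsilon_1>0$ such that $H(1)\le\epsilon_1$ implies $H(\sigma)\le\sigma H(1)$. Consider any sequence of minimizers $u_i$ with $0<\delta_i^2=H_{u_i}(0,1)\to0$, and choose $p_i$ as above. Along a subsequence $p_i\to p$, and $f_i=(u_i-p_i)/\delta_i$ converges to some $f$, weakly in $W^{k,2}(B_1)$ and strongly in $L^2$. We have $\|f\|_{W^{k,2}}\le C$.

The part of $u_i-p_i$ normal to $N$ at $p_i$ is $O(|u_i-p_i|^2)$, so $f$ takes values in $T_pN$. Since $\int_{B_1}e(u_i)\to0$, we have $d\Pi(u_i)\phi\to d\Pi(p)\phi$ strongly in $W^{k,2}$ for each test function $\phi$. Hence \eqref{el} gives $\Delta^kf=0$. By interior estimates, the mean square oscillation of $f$ on $B_r$ is at most $Cr^2$.

Put $\gamma(r)=\limsup_i\delta_i^{-2}H_{u_i}(0,r)$. By \eqref{cacc} at scale $r$, we have $\gamma(r/2)\le\frac18\gamma(r)+Cr^2$. Since $\gamma(1)=1$, we get $\gamma(2^{-l})\le C_14^{-l}$, with $C_1$ independent of the sequence. The claim follows by contradiction, for any $\sigma=2^{-l}<1/C_1$.

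Take $\epsilon_0=2^{-n}\epsilon_1$. Iterating the claim, we obtain $H_u(y,r)\le Cr$ for $y\in B_{1/2}$ and $r\le\frac12$. By Morrey's lemma $u$ is bounded in $C^{0,1/2}(B_{1/2})$, and by \cite{GS} it is smooth there.

It remains to prove the estimates. Applying $\Delta^k$ to $u=\Pi(u)$ and using $d\Pi(u)\Delta^ku=0$, we get a scale-invariant system $\Delta^ku=\mathcal F(u,\nabla u,\dots,\nabla^{2k-1}u)$ with smooth $\mathcal F$. Fix $J\ge2k$ and let $S=\sum_{j=1}^J|\nabla^ju|^{1/j}$. Suppose that $\max_{|x|\le1/4}(\frac14-|x|)S(x)$ tends to infinity along a sequence of such maps. Rescaling at the maximum points, we obtain solutions with $S(0)=1$ and $S\le2$ on $B_1$. By Schauder estimates a subsequence converges in $C^J(B_{1/2})$. The uniform H\"older bound forces the limit to be constant, which contradicts $S(0)=1$.
\end{proof}

\begin{lemma}\label{closed}
If $u$ is energy-minimizing, then $\cH^d(\Sing(u))=0$. If energy-minimizing maps $u_i$ converge weakly in $W^{k,2}_{loc}$ to $u$, and $x_i\in\Sing(u_i)$ converge to $x\in\Omega$, then $x\in\Sing(u)$.
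\end{lemma}

\begin{proof}
By Lemma \ref{epsreg} and H\"older's inequality, $r^{-d}\int_{B_r(x)}e(u)\ge c$ for every singular point $x$ and all small $r$. Since $e(u)\in L^1_{loc}$, the set of such points is $\cH^d$-null. If $x$ is a regular point of $u$, then $H_u(x,r)<\epsilon_0$ for some $r$. By Theorem \ref{main3} the same holds for $u_i$ when $i$ is large, so $u_i$ is smooth in $B_{r/2}(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
First we bound the dimension. Suppose that $\cH^s(\Sing(u))>0$ for some $s>d-1$. At $\cH^s$-almost every singular point $y$, the Hausdorff content satisfies
\begin{equation}\label{content}
\limsup_{r\to0}r^{-s}\cH^s_\infty\big(\Sing(u)\cap\overline{B_r(y)}\big)>0 .
\end{equation}
Take a tangent map $v$ at such a point, along radii which realize the upper limit. By Theorem \ref{main2}, $v$ is a homogeneous minimizer. By Lemma \ref{closed}, any open cover of $\Sing(v)\cap\overline{B_1}$ eventually covers the singular sets of the rescaled maps in $\overline{B_1}$. Hence $\cH^s(\Sing(v))>0$.

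Suppose that $v$ is invariant under translations along a subspace $V$ with $\dim V\le d-1$; initially $V=\{0\}$. Since $\cH^s(V)=0$, there is a point $y\notin V$ at which \eqref{content} holds for $v$. The corresponding tangent map is again a homogeneous minimizer whose singular set has positive $\cH^s$ measure. Because $v$ is homogeneous, this tangent map is invariant along $V\oplus\R y$. After $d$ steps we reach a minimizer whose singular set contains a $d$-dimensional plane. This contradicts Lemma \ref{closed}. Hence $\dim_\cH\Sing(u)\le d-1$.

Let $d=1$, and suppose that singular points $x_i\ne x$ converge to $x\in\Omega$. A tangent map at $x$ along the radii $|x_i-x|$ is singular at a unit vector, and therefore along a ray. This again contradicts Lemma \ref{closed}.

\medskip
Next we prove the integrability. Fix $j\geq1$ and $q\in(2k,2k+1)$, and put $s=n-q>d-1$. Let $\cK_\Lambda$ be the set of minimizers $v$ on $B_4$ with $r^{-d}E(v;B_r(x))\le\Lambda$ for all balls $B_r(x)\subset B_4$. By Theorem \ref{main3} it is compact in $W^{k,2}_{loc}$. By \eqref{morrey}, a small rescaling of $u$ at any point lies in some $\cK_\Lambda$.

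For $v\in\cK_\Lambda$ we have $\cH^s(\Sing(v))=0$. So we can cover $\Sing(v)\cap\overline{B_1}$ by finitely many open balls $B_{r_i}(x_i)$ with
\begin{equation}\label{cover}
x_i\in\overline{B_1},\qquad r_i\le\tfrac12,\qquad\sum r_i^s\le\tfrac12 .
\end{equation}
The rest of $\overline{B_1}$ is covered by finitely many balls $B_{r/8}(y)$ with $B_r(y)\Subset B_4$ and $H_v(y,r)<\epsilon_0$. These inequalities persist in a neighborhood of $v$. By compactness there are a constant $C_0$ and finitely many families \eqref{cover} with the following property: every $v\in\cK_\Lambda$ is smooth, with $|\nabla^jv|^{q/j}\le C_0$, on the complement in $\overline{B_1}$ of one of these families.

The maps $v(x_i+r_i\,\cdot)$ belong to $\cK_\Lambda$, so we can iterate. The balls of the $m$-th generation satisfy $\sum r^s\le2^{-m}$; in particular their total volume is at most $C2^{-m}$. The integral of $|\nabla^jv|^{q/j}$ scales like $r^s$. Hence its value on the complement in $B_1$ of these balls is at most $C_0|B_1|\sum_{l<m}2^{-l}$. By Fatou's lemma,
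\[
\int_{B_1}|\nabla^jv|^{q/j}\le2C_0|B_1| .
\]

\medskip
Finally we construct the example. First let $n=2k+1$, and let $R_i$ be the reflection of $\R^n$ in the $i$-th coordinate. The maps $f:\R^n\to\R^n$ with $f(x+e_i)=R_if(x)$ for all $i$ are the sections of a vector bundle of rank $n$ over $\R^n/\Z^n$. The section $f_0=(\sin\pi x_1,\dots,\sin\pi x_n)$ has exactly one zero, which is transverse. So the mod $2$ Euler number is nonzero, and there is no continuous section of unit length.

On the other hand $f_0/|f_0|\in W^{k,2}$, since $n>2k$. By the direct method, the energy attains its minimum among $W^{k,2}$ sections of unit length. In any ball of radius $\frac14$, this minimizer $u$ is an energy-minimizing map into $S^{2k}$. It must have a singular point, which is isolated. If $\nabla u$ were in $L^n$ near that point, the tangent maps there would be constant by H\"older's inequality, contrary to Lemma \ref{closed}.

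For $n>2k+1$ we take $\tilde u(x,y)=u(x)$, with $x$ in such a ball and $y\in\R^{n-2k-1}$. Almost every slice $v(\cdot,y)$ of a competitor $v$ is a competitor for $u$, and $|\nabla^kv|\ge|\nabla_x^kv|$. So $\tilde u$ is energy-minimizing, and it has the stated properties.
\end{proof}

\section{Appendix}

\subsection{The numbers $n_k$}

\begin{prop}
We have $n_2=\infty$, $n_3=30$, and $2k+4\le n_k<\infty$ for $k\ge3$. If $k\ge33$, then $n_k=2k+4$.
\end{prop}

\begin{proof}
Fix $\tau>0$ and write $\alpha(a)=\arg(a+i\tau)$. This is a positive, decreasing, convex function of $a\ge0$, with $\alpha(0)=\frac\pi2$ and $\frac\pi2-\frac a\tau\le\alpha(a)\le\frac\tau a$.

If $k=2$, then $\vartheta(i\tau)<\alpha(0)+\alpha(2)<\pi$. If $k\ge3$, we choose $\tau$ with $\sum_{j<k}\alpha(2j)>\pi$ and let $n\to\infty$; this shows that $n_k<\infty$. If $d=4$, the sum \eqref{angle} telescopes:
\[
\vartheta(i\tau)=\alpha(0)+\alpha(2)-\alpha(2k)-\alpha(2k+2)<\pi .
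\]
Hence $n_k\ge2k+4$. Passing to $d=5$ adds the terms $\alpha(2j+4)-\alpha(2j+5)$. By convexity their sum is at least $\frac12(\alpha(4)-\alpha(2k+4))$. So for $d=5$,
\[
\vartheta(i\tau)\ge\frac{5\pi}4-\frac4\tau-\frac{5\tau}{4k}.
\]
At $\tau=4\sqrt{k/5}$ the right side is $\frac{5\pi}4-2\sqrt{5/k}$, which exceeds $\pi$ for $k\ge33$.

If $k=3$, then $0<\vartheta(i\tau)<\frac{3\pi}2$. So $\vartheta(i\tau)=\pi$ exactly when $\im P_0(i\tau)=0$. We compute
\[
-\im P_0(i\tau)=(n-6)\,\tau\,\big(3\tau^4-(n^2-24n+68)\tau^2+8(n-2)(n-4)\big).
\]
For $n=30$ the last factor is $3\tau^4-248\tau^2+5824$, which has no real root. For $n=31$ it is $3(\tau^4-95\tau^2+2088)$, which vanishes at $\tau^2=\frac12(95\pm\sqrt{673})$.
\end{proof}

\subsection{High dimensions and a conjecture}

When $n>n_k$, Theorem \ref{main3} and Lemmas \ref{epsreg} and \ref{closed} still hold. They give the following.

\begin{prop}
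Let $n>2k$ and $\Lambda>0$. There is $s<n-2k$ such that $\dim_\cH(\Sing(v)\cap B_1)\le s$ for every $v\in\cK_\Lambda$.
\end{prop}

\begin{proof}
We repeat the covering argument in the proof of Theorem \ref{main1}, using Lemma \ref{closed} to choose the families with $\sum r_i^d\le\frac14$. Only finitely many families occur, so they all satisfy \eqref{cover} for some $s<d$. The balls of the $m$-th generation cover $\Sing(v)\cap B_1$ and satisfy $\sum r^s\le2^{-m}$.
\end{proof}

Without monotonicity, nothing obvious prevents a singularity from splitting into many smaller ones which later regain the original density. We therefore expect that Theorem \ref{main1} does not extend to all dimensions, although we have no proof of this.

\begin{conj}
For $k\ge3$ and $n$ sufficiently large, there are a closed manifold $N$ and an energy-minimizing map $u:B_1\to N$ with $\dim_\cH\Sing(u)>n-2k-1$.
\end{conj}

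\end{document}
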